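\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}[thm]{Main Theorem}
\newtheorem{maincor}[thm]{Main Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cob}{\mathrm{Cob}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\FI}{\mathrm{FI}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
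\newcommand{\cW}{\mathcal{W}}
\newcommand{\brac}{\langle k\rangle}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\dist}{dist}

\title{Cobordism Categories of Singular Manifolds:\\ Smooth, Piecewise Linear and Topological}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the homotopy type of cobordism categories with arbitrary conically smooth singularities, with arbitrary polyhedral singularities, and of smooth, PL or topological manifolds with arbitrary corners. There is no restriction on the dimension or on the tangential structure. In each case the classifying space is $\Omega^{\infty-1}$ of the homotopy colimit of the compactly supported stable cohomotopy spectra of the local models. For smooth $\brac$-manifolds this is Genauer's theorem. For topological manifolds it removes the hypothesis $d\neq 4$ from the theorem of Gomez Lopez and Kupers. As an application we obtain a cofibre sequence describing the effect of admitting a new singularity.
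\end{abstract}
\begin{center}
Mathematics Subject Classification 57R90, 57N70, 57N80, 57Q20, 55P47
\end{center}

\section{Introduction}

Cobordism categories of manifolds with corners and singularities are the domains of field theories with boundary conditions and defects. Their classifying spaces govern the invertible theories. For smooth manifolds, Galatius, Madsen, Tillmann and Weiss \cite{GMTW} proved that the classifying space is $\Omega^{\infty-1}MT(d)$. Genauer \cite{Ge} extended this to smooth $\brac$-manifolds, that is, manifolds with corners whose faces carry labels from $\{1,\dots,k\}$, distinct at every corner. The spectrum then becomes the total cofibre of a cube of Thom spectra.

Our main result is one formula that needs neither the labels, nor the restriction to corners, nor smoothness. For a locally compact space $U$, let $D(U)$ be the Spanier--Whitehead dual of its one-point compactification. A structure $\theta$ specifies which local models are allowed and what tangential data they carry. Let $\cB_\theta$ be the $\infty$-category of these models and their open embeddings. Then
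\[
B\Cob_\theta\;\simeq\;\Omega^{\infty-1}\hocolim_{U\in\cB_\theta}D(U).
\]
We prove this for all conically smooth stratified spaces, for all filtered polyhedra, and for all smooth, PL and topological manifolds with corners. Genauer's cube appears because $D(U)\simeq 0$ when $U$ has a boundary or a corner.

Several special cases have been established since \cite{Ge}. Perlmutter \cite{Pe} treated smooth manifolds with Baas--Sullivan singularities, and Gomez Lopez \cite{GL} treated PL manifolds. Gomez Lopez and Kupers \cite{GLK} treated topological manifolds, with or without boundary, of dimension $d\neq4$. They reduce to the smooth case by smoothing theory, and they note that for $d=4$ their argument would need a parametrized stable smoothing theory. We use no smoothing theory and obtain
\[
B\Cob^{\Top}_4\simeq\Omega^{\infty-1}MT\Top(4).
\]
Bordism categories with general singularities were sketched by Lurie \cite[\S4.3]{Lu}, and a conically smooth version was recently constructed by Freire de Andrade \cite{FdA}. To our knowledge the theorem is new for topological $4$-manifolds, for PL and topological corners of codimension at least two, for unlabelled corners, and for general smooth or PL singularities.

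The proof owes a good deal to earlier work. The use of sheaves comes from Madsen and Weiss \cite{MW} and \cite{GMTW}; see \cite{BBP} for sheaves of spaces. Delooping by manifolds that are proper over $\R^n$ is due to Galatius \cite{Ga} and Galatius and Randal-Williams \cite{GRW}; see also \cite{Ay,RW,GLK}. Our delooping argument is a form of Gromov's proof that microflexible sheaves on open manifolds satisfy the $h$-principle \cite[\S2.2]{Gr}, arranged in the categorical manner of Kupers \cite{Ku}. The language of local models is that of Ayala, Francis and Tanaka \cite{AFT}. The point of departure is that we do not embed our manifolds in $\R^n$, but only map them there continuously and properly. The resulting moduli space is a colimit of mapping spaces, so it can be identified stably without derivatives or normal bundles.

One natural case is left open. For topological stratified spaces with general links, two of the three steps of the proof go through, but the third needs a transversality statement that we have only for corners (Remark \ref{CS}). We also do not treat extended cobordism categories.

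The paper is organized as follows. \textbf{Section 2} introduces singular manifolds and their families, and \textbf{section 3} introduces structures and their spectra. The cobordism category is defined and the main theorem stated in \textbf{section 4}. The proof is in \textbf{section 5} and the applications are in \textbf{section 6}. \textbf{Section 7} is an appendix proving the two geometric facts that we need. Throughout, limits and colimits of spaces, spectra and sheaves are homotopy limits and colimits.

\section{Singular manifolds and their families}

\begin{defn}\label{geom}
We fix one of the following four \emph{geometries}, and call its objects \emph{singular manifolds}.
\begin{itemize}
\item[(G1)] Smooth manifolds with corners, with no condition on the faces.
\item[(G2)] Conically smooth stratified spaces \cite{AFT}.
\item[(G3)] Filtered polyhedra. These are polyhedra with a function, called depth, to $\mathbb N$ such that each set $\{\text{depth}\geq j\}$ is a closed subpolyhedron. Isomorphisms are depth-preserving PL homeomorphisms. PL manifolds with corners are examples.
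\item[(G4)] Topological manifolds with corners. These are spaces with a depth function, locally isomorphic to $\R^m\times[0,\infty)^j$, where the depth counts the vanishing coordinates among the last $j$. Isomorphisms are depth-preserving homeomorphisms.
\end{itemize}
Singular manifolds are Hausdorff and second countable. An \emph{embedding} is an isomorphism onto an open subset. A \emph{parameter space} is an open subset of a Euclidean space. Maps of parameter spaces are smooth in (G1) and (G2), PL in (G3), and continuous in (G4).
\end{defn}

The \emph{basics} are the local models. They are $\R^m\times[0,\infty)^j$ in (G1) and (G4), and $\R^m\times cL$ in (G2) and (G3), where $cL$ is the open cone on a compact $L$. We use two properties of them. Every point of a singular manifold has arbitrarily small basic neighbourhoods. Also, by radial shrinking, the centre of a basic $U$ has a neighbourhood basis $U_1\supset U_2\supset\cdots$ such that each inclusion $U_j\subset U$ is isotopic through embeddings to an isomorphism.

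\begin{defn}
A \emph{family} $E/T$ is a singular manifold $E$ with a map to a parameter space $T$, such that each point of $E$ has a neighbourhood isomorphic over $T$ to a product $T'\times U$ with $T'\subset T$ open. It is \emph{proper} if $E\to T$ is. A \emph{map} $E'/T'\to E/T$ is a map $g\colon T'\to T$ of parameter spaces together with a local isomorphism $E'\to g^*E$ over $T'$. It is an \emph{embedding} if the latter is injective.
\end{defn}

The fibres $E_t$ need not be compact or isomorphic to one another. A \emph{product chart} about a compact set $K\subset E_t$ is an embedding $e\colon T'\times N\to E$ over $T$, where $T'\ni t$ and $N\supset K$ are open in $T$ and $E_t$, and $e(t,-)$ is the inclusion.

\begin{prop}[Union lemma]\label{U}
Every compact $K\subset E_t$ has a product chart. It can be chosen to agree near $\{t\}\times K_0$ with a given product chart about a compact $K_0\subset K$.
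\end{prop}

\begin{defn}
A \emph{cut} $c$ in a family $E/T$ consists of
\begin{itemize}
\item[i)] a proper family $M/T$ and a germ along $M\times0$ of an embedding $M\times\R\to E$ over $T$, by which we regard $M$ as a subset of $E$;
\item[ii)] a partition of $E\setminus M$ into open sets $E^-$ and $E^+$ containing the negative and the positive half of this bicollar.
\end{itemize}
We write $c_0<c_1$ if $E_0^-\cup M_0\subset E_1^-$. This relation is transitive.
\end{defn}

\begin{prop}[Transversality]\label{T}
Let $W$ be a singular manifold and $f\colon W\to\R$ continuous and proper. Then $W$ has a cut with $\{f\leq-1\}\subset W^-$ and $\{f\geq1\}\subset W^+$.
\end{prop}

Both propositions are proved in the appendix. They and the two properties of basics are all that the main theorem needs from the geometry.

Our moduli objects will be \emph{sheaves}, meaning sheaves of spaces on the site of parameter spaces. Equivalences of sheaves are detected on stalks, since parameter spaces have finite dimension \cite[\S7.2]{HTT}. The \emph{shape} $\cF\mapsto|\cF|$ is the colimit-preserving functor on presheaves that sends a parameter space to its homotopy type. Explicitly $|\cF|=\colim_{[q]}\cF(\Delta^q_e)$, where $\Delta^q_e\cong\R^q$ is the extended simplex; the two descriptions agree because they agree on representables.

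The shape takes open covers to colimits, so it inverts stalkwise equivalences of presheaves. It preserves finite products, because it does so on representables. Hence a \emph{concordance} $\cF\times\R\to\cG$ gives a homotopy of shapes. Each component of $|\cF|$ contains a point of $\cF(\mathrm{pt})$. The sheaf of continuous maps to a topological space $X$ has shape $X$.

Call $\cF\to T$ \emph{acyclic} if $|\cF\times_TT'|\to|T'|$ is an equivalence for every $T'\to T$. This holds if a concordance over $T$ retracts $\cF$ onto a section. For example, it holds if $\cF$ is the sheaf of functions satisfying a convex condition that has a solution. Filtered colimits of acyclic maps are acyclic.

\begin{lemma}\label{crit}
Let $\cF\to\cG$ be a map of sheaves whose pullback along each section $T\to\cG$ is acyclic locally on $T$. Then $|\cF|\simeq|\cG|$.
\end{lemma}
\begin{proof}
The sections with acyclic pullback form a subpresheaf with the same stalks as $\cG$. So $\cG$ is the colimit of the corresponding $T$, and $\cF$ is the colimit of the pullbacks. Now apply the shape.
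\end{proof}

We write $\|X_\bullet\|$ for the colimit of a semisimplicial space or sheaf.

\section{Structures and spectra}

Let $\Emb(W,W')$ be the sheaf of embeddings $T\times W\to T\times W'$ over $T$. Let $\cM$ be the $\infty$-category of singular manifolds with mapping spaces $|\Emb(W,W')|$, and $\cB\subset\cM$ the full subcategory of basics.

Let $\cT$ be the ordinary category of the trivial families $\R^q\times W/\R^q$ and their embeddings. Then \emph{$\cM$ is the localization of $\cT$ at the projections $\R^q\times W\to W$.} Indeed, a presheaf $P$ on $\cT$ is reflected into the presheaves inverting these maps by the usual singular construction $\colim_{[p]}P(\Delta_e^p\times-)$. This construction takes the presheaf represented by $W'$ to $|\Emb(-,W')|$.

\begin{defn}
A \emph{structure} is a presheaf of spaces $\theta$ on the category of families such that
\begin{itemize}
\item[i)] $\theta$ has descent for collections of open subfamilies $E_i/T_i\subset E/T$ with $\bigcup E_i=E$;
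\item[ii)] $\theta(E/T)\to\theta(E\times\R/T\times\R)$ is an equivalence.
\end{itemize}
By ii), $\theta$ defines a presheaf on $\cM$. We write $\cM_\theta$ and $\cB_\theta$ for the $\infty$-categories of pairs $(W,\ell)$ with $\ell\in\theta(W)$, and $W$ in $\cM$ or $\cB$ respectively.
\end{defn}

The space $\theta(W)$ may be empty, so a structure also prescribes the dimension and the allowed singularities. For a space $B$ over $B\Top(d)$, for instance, let $\theta(E/T)$ be the space of lifts to $B$ of the vertical tangent microbundle if all fibres are $d$-manifolds without boundary, and let it be empty otherwise.

For a family $E/T$ and a basic $U$, let $\tau_E(U)$ be the shape of the sheaf that sends $T'$ to the set of maps $T'\times U/T'\to E/T$.

\begin{lemma}\label{tau}
The functor $E\mapsto\tau_E$ takes open covers to colimits of presheaves on $\cB$. For a singular manifold $W$ we have $\tau_W(U)\simeq|\Emb(U,W)|$.
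\end{lemma}
\begin{proof}
Restriction from $U$ to $U_j$ does not change the shape. Passing to the colimit over $j$, we may replace maps by their germs at the centre of $U$. Germs of local isomorphisms are germs of embeddings, which gives the second claim. A germ lies in an open subfamily exactly when its centre does. So an open cover of $E$ gives a cover of the sheaf of germs by subsheaves, compatibly with intersections. This gives the first claim.
\end{proof}

Consequently every presheaf $\theta_0$ on $\cB$ is the restriction of a structure, namely $\theta(E/T)=\Map(\tau_E,\theta_0)$. Thus our structures include all the tangential structures of \cite{AFT}.

For a locally compact $W$ let $W^+$ be its one-point compactification. Let $D(W)$ be the spectrum associated to the prespectrum $\{\Map_*(W^+,S^n)\}_n$. It is covariant for embeddings, by extension by the base point, and defines a functor on $\cM$.

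For $V\subset W$ open there is a cofibre sequence $D(V)\to D(W)\to D(W\setminus V)$, by Borsuk's homotopy extension theorem. Also $D$ takes directed unions of open sets to colimits. To see this, compose with a self-map of $S^n$ that is homotopic to the identity and collapses a neighbourhood of the base point; this makes a compact family of maps compactly supported. It follows that $D$ is a cosheaf on each $W$.

\begin{defn}
The spectrum of a structure $\theta$ is $MT\theta:=\hocolim_{(U,\ell)\in\cB_\theta}D(U)$.
\end{defn}

\begin{prop}\label{kan}
The functor $D$ on $\cM$ is the left Kan extension of its restriction to $\cB$. Hence $MT\theta\simeq\hocolim_{(W,\ell)\in\cM_\theta}D(W)$.
\end{prop}
\begin{proof}
The Kan extension sends $W$ to the coend $\tau_W\otimes_\cB D$, so it is a cosheaf by Lemma \ref{tau}. Its map to $D$ is an equivalence on basics. The terminal sheaf on $W$ is the colimit of the poset of basic open subsets. This can be checked on stalks, as $W$ is locally of finite dimension, and the basic neighbourhoods of a point form a cofiltered poset. So the map of cosheaves is an equivalence on $W$. Finally, $\theta\otimes_\cM D\simeq\theta|_\cB\otimes_\cB D$ by the universal property of the Kan extension.
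\end{proof}

\section{Cobordism Categories and Statement of Main Theorem}

We describe the cobordism category by its nerve. As in \cite{GLK} we omit identity morphisms, which does not affect the classifying space. The \emph{core} of a chain of cuts $c_0<\dots<c_p$ in $E/T$ is the closed set $K=E\setminus(E_0^-\cup E_p^+)$.

\begin{defn}
Let $\cE_p$ be the sheaf of families $E/T$ with $\ell\in\theta(E/T)$ and cuts $c_0<\dots<c_p$ whose core is proper over $T$. Let $\Cob_p$ be the sheaf of germs of such data along the core. Forgetting cuts makes both into semisimplicial sheaves, and we put
\[
B\Cob_\theta:=\big\|\,|\Cob_\bullet|\,\big\|.
\]
\end{defn}

Over a point, a core $K$ is a string of $p$ composable compact cobordisms between $M_0,\dots,M_p$, with germs of collars. Let $\theta(K)$ be the space of germs of structures along $K$. Let $\Aut(K)$ be the sheaf of automorphisms of the germ that preserve the cuts and are products near each $M_i$.

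\begin{lemma}\label{nerve}
$|\Cob_p|\simeq\coprod_{[K]}\theta(K)_{h|\Aut(K)|}$, the sum being over isomorphism classes.
\end{lemma}
\begin{proof}
Near $t\in T$, Proposition \ref{U} trivializes the proper families $M_i$. The bicollars then give a product chart about $\bigcup M_{i,t}$, and the same proposition extends it to one about $K_t$. Over a small connected neighbourhood of $t$ this chart contains the core and respects the cuts. So every germ of a family with cuts is locally constant. The sheaf $T\mapsto\theta(T\times N/T)$ is constant for every $N$, by ii). Hence $\Cob_p$ is the sum of the quotients of the constant sheaves $\theta(K)$ by $\Aut(K)$, and the shape preserves these quotients.
\end{proof}

These are the usual spaces of composable cobordisms. In particular, the categories of \cite{GMTW,Ge,GL,GLK} differ from ours only by contractible choices, namely an embedding in $\R^\infty$ and real coordinates for the cuts. They therefore have the same classifying spaces.

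\begin{mainthm}\label{main}
In each of the geometries (G1)--(G4), and for every structure $\theta$,
\[
B\Cob_\theta\;\simeq\;\Omega^{\infty-1}MT\theta .
\]
\end{mainthm}

To state the case of $\brac$-manifolds, let $\CAT$ be $\mathrm O$, $\mathrm{PL}$ or $\Top$. Let $B(I)\to B\CAT(d-|I|)$ be a map of cubes indexed contravariantly by the subsets $I\subset\{1,\dots,k\}$, with $B(I)$ empty if $|I|>d$. A structure on a $d$-dimensional $\brac$-manifold is a compatible system of lifts of the tangent bundles of the faces $\bigcap_{i\in I}\partial_iW$. (Our $d$ is Genauer's $d+k$.)

\begin{maincor}\label{maincor}
For $\CAT=\mathrm O$, $\mathrm{PL}$ or $\Top$, and all $d,k\geq0$, the cobordism category of $d$-dimensional $\CAT$ $\brac$-manifolds with such a structure has classifying space
\[
\Omega^{\infty-1}\cofib\Big(\hocolim_{I\neq\emptyset}\Sigma^{-|I|}B(I)^{-\gamma_{d-|I|}}\longrightarrow B(\emptyset)^{-\gamma_d}\Big).
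\]
\end{maincor}

This is deduced from the theorem in section 6.

\section{Proof of Main Theorem}

We compare both sides with moduli spaces of singular manifolds that are proper over $\R^n$.

\begin{defn}
For a locally compact space $Y$, let $\Psi(Y)(T)$ be the space of triples $(E,\ell,f)$. Here $E/T$ is a family, $\ell\in\theta(E/T)$, and $f\colon E\to Y$ is a continuous map such that $E\to T\times Y$ is proper. Precisely, it is the colimit of $\theta(E/T)$ over the groupoid of pairs $(E,f)$.
\end{defn}

The construction is covariant for proper maps of $Y$, and is pointed by the empty family. One can equally consider triples that are proper over an open subset of $T\times Y$. These glue along open covers; the glued space is Hausdorff because it is so locally over the Hausdorff space $T\times Y$. They also pull back along local homeomorphisms over $T$, since a space with a local homeomorphism to $E$ inherits its local structure.

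Thus $\Psi(Y)$ is a sheaf, and pulling back along a one-parameter family of local homeomorphisms is a concordance. In particular, restriction along an open embedding that is isotopic to a homeomorphism is an equivalence on shapes.

The space $|\Psi(\R^n\times[0,\infty))|$ is contractible, by the concordance that translates $f$ to infinity in finite time and is empty afterwards. So the squares
\begin{equation}\label{square}
\begin{array}{ccc}
|\Psi(\R^n)|&\longrightarrow&|\Psi(\R^n\times[0,\infty))|\\
\downarrow&&\downarrow\\
|\Psi(\R^n\times(-\infty,0])|&\longrightarrow&|\Psi(\R^{n+1})|
\end{array}
\end{equation}
make the spaces $|\Psi(\R^n)|$ into a prespectrum. We prove three statements.

\begin{prop}\label{P1}
$B\Cob_\theta\simeq|\Psi(\R)|$.
\end{prop}
\begin{prop}\label{P2}
The spectrum associated to $\{|\Psi(\R^n)|\}_n$ is $MT\theta$.
\end{prop}
\begin{prop}\label{P3}
The square \eqref{square} is cartesian for $n\geq1$.
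\end{prop}

Together they give the main theorem:
\[
B\Cob_\theta\;\simeq\;|\Psi(\R)|\;\simeq\;\colim_n\Omega^{n-1}|\Psi(\R^n)|\;\simeq\;\Omega^{\infty-1}MT\theta .
\]
Only the first uses transversality.

\subsection*{Cutting}

\begin{proof}[Proof of Proposition \ref{P1}]
Say that a cut is \emph{adapted} to $f\colon E\to\R$ if, locally over $T$, the function $f$ is bounded above on $E^-$ and below on $E^+$. Let $\cD_p$ be the sheaf of $(E,\ell,f)\in\Psi(\R)$ with adapted cuts $c_0<\dots<c_p$. Their core is automatically proper, so we have maps
\[
\Cob_\bullet\longleftarrow\cE_\bullet\longleftarrow\cD_\bullet\longrightarrow\Psi(\R).
\]

\emph{The map $\|\cD_\bullet\|\to\Psi(\R)$ is an equivalence.} On stalks at $t$, its fibre over $(E,\ell,f)$ is the nerve of the set of adapted cuts defined near $t$, with the relation $<$. This nerve is contractible if every finite set of cuts, including the empty set, has an upper bound for $<$.

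Given finitely many cuts $c_i$, translate $f$ and shrink $T$ so that $f<-2$ on each $E_i^-\cup M_i$. Take a cut $(M,E_t^\pm)$ of $E_t$ as in Proposition \ref{T}. Proposition \ref{U}, applied to $E_t\cap f^{-1}[-3,3]$, gives a product chart $e\colon T'\times N\to E$ with $N=E_t\cap f^{-1}(-3,3)$. For $T'$ small, properness ensures that the image of $e$ contains $f^{-1}[-2,2]$ over $T'$, and we have $|fe(s,x)-f(x)|<1$. Then $e(T'\times M)$, with the product bicollar and the sides
\[
E^\pm=e\big(T'\times(N\cap E_t^\pm)\big)\cup\{\pm f>2\},
\]
is an adapted cut over $T'$. It lies above every $c_i$.

\emph{The map $|\cD_p|\to|\cE_p|$ is an equivalence.} The condition that $f$ be proper over $T$ and adapted is convex, since it says that $f$ tends to $-\infty$ on $E_0^-$ and to $+\infty$ on $E_p^+$. To find a solution, choose $\rho\colon E\to[0,\infty)$ that is proper over $T$ and vanishes on the core. Put $f=-\rho$ on $E_0^-$ and $f=\rho$ elsewhere. Now apply Lemma \ref{crit}.

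\emph{The map $|\cE_p|\to|\Cob_p|$ is an equivalence.} Take a section $T\to\Cob_p$ and shrink $T$ so that it has a representative. For large $j$, let $E(j)$ be the union of the core with the two outer half-collars of length $1/j$. After any base change these are, locally in the base, cofinal among the neighbourhoods of the core.

Therefore $\cE_p\times_{\Cob_p}T=\colim_j\cF_j$. Here $\cF_j$ is the sheaf over $T$ of elements $E$ of $\cE_p$ together with an embedding of $E(j)$ that preserves structures and cuts and identifies the cores. The open subfamily
\[
\big(E\times(-\infty,\tfrac12)\big)\cup\big(E(j)\times\R\big)\subset E\times\R
\]
is a concordance retracting $\cF_j$ onto the section $E(j)$. Lemma \ref{crit} finishes the proof.
\end{proof}

\subsection*{The stable homotopy type}

\begin{proof}[Proof of Proposition \ref{P2}]
Let $P$ be any presheaf on the category of families and \emph{embeddings}. Define a presheaf $\Psi_P(Y)$ as before, with $P$ in place of $\theta$. This construction preserves colimits in $P$.

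Suppose $P$ is represented by $\R^q\times W/\R^q$. A section of $\Psi_P(Y)$ over $T$ is then a map $T\to\R^q$, an open set $E\subset T\times W$, and a proper map $E\to T\times Y$ over $T$. The last two amount to a continuous map $T\to\Map_*(W^+,Y^+)$. So $|\Psi_P(Y)|\simeq\Map_*(W^+,Y^+)$.

Now let $P\to\theta$ be the left Kan extension of $\theta|_\cT$. It is the colimit of the presheaves represented by trivial families with a $\theta$-structure. Since $\cT\to\cM$ is a localization, we obtain
\begin{equation}\label{coend}
\hocolim_{(W,\ell)\in\cM_\theta}\Map_*(W^+,Y^+)\simeq|\Psi_P(Y)|\longrightarrow|\Psi(Y)|,
\end{equation}
naturally for proper maps of $Y$.

We claim that \eqref{coend} is an equivalence for $Y=\R^n$. Shrinking the target uses only embeddings of families. So, for both $P$ and $\theta$, we may replace $\Psi(\R^n)$ by $\colim_{\epsilon\to0}\Psi((-\epsilon,\epsilon)^n)$ without changing the shape.

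The stalks of these two presheaves at $t\in T$ lie over the same groupoid of germs of pairs $(E,f)$. By properness, the fibres over $(E,f)$ are the colimits of $P$ and of $\theta$ over all open subfamilies $E'/T'$ containing the compact set $E_t\cap f^{-1}(0)$, with $t\in T'$. By Proposition \ref{U}, the subfamilies isomorphic to objects of $\cT$ are cofinal. On these $P$ and $\theta$ agree. The claim follows.

If $Y$ is empty or a half-space, both sides of \eqref{coend} are contractible; note that $\cM_\theta$ has the initial object $\emptyset$. Hence the prespectrum $\{|\Psi(\R^n)|\}$ is the levelwise colimit over $\cM_\theta$ of the prespectra $\{\Map_*(W^+,S^n)\}$. Its spectrum is $\hocolim_{\cM_\theta}D(W)$, which is $MT\theta$ by Proposition \ref{kan}.
\end{proof}

\subsection*{Delooping}

It remains to prove Proposition \ref{P3}. Fix $n\geq1$, write points of $\R^n\times\R$ as $(u,h)$, and use the maximum norm. For $\lambda,\rho\in\{\mathrm b,\mathrm u\}$ (bounded or unrestricted) define a subsheaf $X^{\lambda\rho}\subset\Psi(\R^{n+1})$ as follows. If $\lambda=\mathrm b$ we require $h\circ f$ to be bounded below, locally over $T$. If $\rho=\mathrm b$ we require it to be bounded above.

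The square \eqref{square} maps to the square of the $|X^{\lambda\rho}|$ by an equivalence at each corner. For $X^{\mathrm{bb}}$ this follows by scaling $h$ to zero, and the two mixed corners are contractible by translation. So it suffices to show that the latter square is cartesian.

For a closed interval $J\subset\R$, possibly unbounded or a point, let $J^\epsilon$ be the open $\epsilon$-neighbourhood of $\{0\}\times J$ in $\R^{n+1}$. Put $\Psi_J=\colim_{\epsilon\to0}\Psi(J^\epsilon)$, and use the same superscripts for boundedness. Restriction $X^{\lambda\rho}\to\Psi_\R^{\lambda\rho}$ is an equivalence on shapes, by shrinking in the $u$-direction. If $J$ and $J'$ meet in a common endpoint $a$, then gluing gives
\begin{equation}\label{glue}
\Psi_{J\cup J'}\simeq\Psi_J\times_{\Psi_{\{a\}}}\Psi_{J'}.
\end{equation}

Let $Q_a(r)$ be the open cube of radius $r$ about $(0,a)$, and $\bar Q_a(r)$ its closure. A \emph{wall} at $a\in10\mathbb Z$ is a triple $o=(N,\ell_N,g)$. Here $N$ is a singular manifold, $\ell_N\in\theta(N)$, and $g\colon N\to Q_a(4)$ is continuous with $g^{-1}\bar Q_a(3)$ compact. We fix a set of walls representing all isomorphism classes.

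A wall defines a point of $\Psi_{\{a\}}$. Let $L^\lambda(o)$ and $R^\rho(o)$ be the fibres over this point of $\Psi^\lambda_{(-\infty,a]}$ and $\Psi^\rho_{[a,\infty)}$. For a wall $o'$ at $b>a$, let $C(o,o')$ be the fibre of $\Psi_{[a,b]}$ over $(o,o')$. Put
\[
\cW_p^{\lambda\rho}=\coprod L^\lambda(o_0)\times C(o_0,o_1)\times\dots\times C(o_{p-1},o_p)\times R^\rho(o_p),
\]
the sum being over walls $o_i$ at $a_0<\dots<a_p$. By \eqref{glue}, this is the sheaf of elements of $\Psi_\R^{\lambda\rho}$ whose germs at the $a_i$ are identified with constant families $o_i$. So it is a semisimplicial sheaf augmented over $\Psi^{\lambda\rho}_\R$.

\begin{lemma}\label{retract}
The square of the $|X^{\lambda\rho}|$ is a retract of the square of the $\big\|\,|\cW^{\lambda\rho}_\bullet|\,\big\|$.
\end{lemma}
\begin{proof}
All constructions below are compatible with the four choices of superscript, which we omit. An \emph{approximate wall} at $a$ in $(E,\ell,f)\in X(T)$ consists of a wall $o=(N,\ell_N,g)$ at $a$, an embedding $e\colon T\times N\to E$ over $T$, and an equivalence $e^*\ell\simeq\ell_N$. We require
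\[
f^{-1}\bar Q_a(2)\subset\operatorname{im}e\qquad\text{and}\qquad\dist\big(fe(s,x),g(x)\big)<1\ \text{ for all }(s,x).
\]

Approximate walls exist near every $t\in T$. Take $N=E_t\cap f^{-1}Q_a(4)$ and $g=f|_N$, and restrict a product chart about $E_t\cap f^{-1}\bar Q_a(4)$. The two conditions hold over a small cube about $t$, by properness and compactness. Over a cube $e^*\ell$ is equivalent to a constant structure, by ii).

Let $\cA_p$ be the sheaf of elements of $X$ with approximate walls at some $a_0<\dots<a_p$. On stalks, each fibre of $\|\cA_\bullet\|\to X$ is a join of nonempty spaces indexed by $10\mathbb Z$. An infinite join of nonempty spaces is contractible, so $\|\cA_\bullet\|\simeq X$.

Let $\cA'_p$ record in addition a continuous map $f'\colon E\to\R^{n+1}$ such that
\[
\dist(f',f)<1\ \text{ everywhere},\qquad f'e_i=g_i\ \text{ on }T\times g_i^{-1}\bar Q_{a_i}(3)\ \text{ for each }i.
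\]
These conditions are convex. They have a solution by a partition of unity. Indeed, the images of the $e_i$ lie over the disjoint cubes $Q_{a_i}(5)$, and the sets on which $f'$ is prescribed are proper over $T$, hence closed in $E$. By Lemma \ref{crit}, $|\cA'_p|\simeq|\cA_p|$.

The triple $(E,\ell,f')$ again lies in $X$. Suppose $f'(y)\in Q_{a_i}(1)$. Then $f(y)\in Q_{a_i}(2)$, so $y=e_i(s,x)$ with $g_i(x)\in Q_{a_i}(3)$, and hence $f'(y)=g_i(x)$. Conversely $g_i(x)\in Q_{a_i}(1)$ implies $f'e_i(s,x)=g_i(x)$. So $e_i$ identifies $(E,\ell,f')$ over $Q_{a_i}(1)$ with the constant family $o_i$.

This defines a semisimplicial map $\cA'_\bullet\to\cW_\bullet$. The straight line from $f'$ to $f$ is a concordance, compatible with face maps, from the composite $\|\cA'_\bullet\|\to\|\cW_\bullet\|\to\Psi_\R$ to the composite $\|\cA'_\bullet\|\to X\to\Psi_\R$. Both maps in the second composite are equivalences on shapes.
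\end{proof}

The next lemma is where we use $n\geq1$: there is room to make a U-turn.

\begin{lemma}\label{uturn}
For every point $w$ of $C(o,o')$, gluing on $w$ gives an equivalence $|L^\lambda(o)|\to|L^\lambda(o')|$.
\end{lemma}
\begin{proof}
Represent $w$ by a point of $\Psi([a,b]^\epsilon)$, and put $L_a=L^\lambda(o)$ and $L_b=L^\lambda(o')$. Let $\Pi$ be the $(u_n,h)$-plane and $S$ the open rectangle $\Pi\cap[a,b]^\epsilon$.

For $x,x'\in\{a,b\}$, an \emph{arc} from $x$ to $x'$ is a smooth immersion $\gamma\colon[0,l]\to S$ with $\gamma(s)=(0,x+s)$ near $s=0$ and $\gamma(s)=(0,x'+s-l)$ near $s=l$. Let $\nu$ be its unit normal field, equal to $\partial/\partial u_n$ at the ends. The thickening
\[
\hat\gamma(u,s)=\gamma(s)+u_n\nu(s)+(u_1,\dots,u_{n-1},0,0)
\]
is a local homeomorphism near $\{0\}\times[0,l]$, and is a translation near each end. So $\hat\gamma^*w$ is a point of $\Psi_{[0,l]}$ whose end germs are translates of those of $w$ at $x$ and $x'$. Gluing it on and translating defines $\Gamma_\gamma\colon L_x\to L_{x'}$.

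Concatenation of arcs corresponds to composition of these maps. A smooth family of arcs, whose lengths may vary, gives a concordance. The map in the statement is $\Gamma_{\gamma_0}$ for the straight arc $\gamma_0$ from $a$ to $b$.

There is an arc $\gamma_1$ from $b$ to $a$ whose tangent has total rotation zero. It makes a U-turn, runs back while crossing the axis, and makes a U-turn in the opposite sense. Both concatenations of $\gamma_0$ and $\gamma_1$ have total rotation zero. It therefore suffices to show that $\Gamma_\kappa$ is an equivalence on shapes for every arc $\kappa\colon[0,l]\to S$ from $x$ to $x$ of total rotation zero.

Translate so that $x=0$. Since $S$ is convex, the rescalings $\kappa_r(s)=r\kappa(s/r)$ are arcs for $0<r\leq1$. Let $\eta\colon(-\infty,0]\to\Pi$ be the curve that runs along the axis and then along $\kappa$. That is, $\eta(s)=(0,s+l)$ for $s\leq-l$ and $\eta(s)=\kappa(s+l)$ for $s\geq-l$.

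By the Whitney--Graustein theorem, immersed plane arcs that agree near their ends and have the same total rotation are regularly homotopic relative to their ends \cite{Sm}. Combining this with a reparametrization gives a regular homotopy $\eta^\sigma$, $\sigma\in[0,1]$, from $\eta$ to $s\mapsto(0,s)$. Each $\eta^\sigma$ equals $s\mapsto(0,s)$ near $0$, and is a translate of it along the axis outside a fixed compact interval. Put $\eta^\sigma_r(s)=r\eta^\sigma(s/r)$. There is a constant $A$ such that, for $r\leq\delta/A$, the arc $\kappa_r$ lies in $\{0\}^{\delta/2}$ and all $\eta_r^\sigma$ lie in $(-\infty,0]^{\delta/2}$.

Write $L_0=\colim_{\delta\to0}L(\delta)$. Here $L(\delta)$ consists of the elements of $\Psi^\lambda((-\infty,0]^\delta)$ together with an identification with $w$ over the cube $\{0\}^\delta$. Let $r\leq\delta/A$. On $L(\delta)$ the map $\Gamma_{\kappa_r}$ is pullback along the thickening of $\eta^0_r$, because $\kappa_r$ stays in that cube. Pullback along the thickenings of the $\eta_r^\sigma$ is then a concordance to the canonical map $L(\delta)\to L_0$. It preserves the germ at $0$ and the condition of being bounded below.

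Preceding this by the shrinking of $\kappa$ to $\kappa_r$, we get a homotopy $H_r$ from $\Gamma_\kappa|_{L(\delta)}$ to the canonical map. These homotopies depend continuously on $r$ and are compatible with decreasing $\delta$. In particular $\Gamma_\kappa$ is the identity on $\pi_0|L_0|$.

Let $y$ be a point of $L(\delta_0)$. Its tracks under the $H_r$, for $r\leq\delta_0/A$, are homotopic relative to their endpoints. Every class in $\pi_i(|L_0|,y)$ comes from some $L(\delta)$ with $\delta\leq\delta_0$. So $\Gamma_\kappa$ acts on $\pi_i(|L_0|,y)$ by change of base point along this one path class, which is an isomorphism.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P3}]
Consider the map of semisimplicial spaces $|\cW_\bullet^{\mathrm b\rho}|\to|\cW_\bullet^{\mathrm u\rho}|$. It forms a cartesian square with each face map. For $d_i$ with $i>0$ this is clear from the product decomposition. For $d_0$ it follows from Lemma \ref{uturn}, applied to both values of $\lambda$.

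For a semisimplicial map with this property, the homotopy fibre of the realization over a vertex is the homotopy fibre in degree zero \cite[Theorem 2.12]{ERW}. Here that is a homotopy fibre of $|L^{\mathrm b}(o)|\to|L^{\mathrm u}(o)|$, which does not depend on $\rho$. So the square of realizations is cartesian. Retracts of cartesian squares are cartesian, and Lemma \ref{retract} completes the proof.
\end{proof}

This proves Main Theorem \ref{main}.

\begin{remark}\label{CS}
Siebenmann's isotopy extension theorem, and hence Proposition \ref{U}, holds for all of his locally conelike topological stratified sets \cite{Si}. So do the two properties of basics. The proofs above therefore give $|\Psi(\R^n)|\simeq\Omega^{\infty-n}MT\theta$ for $n\geq1$ in that generality, together with a map $B\Cob_\theta\to\Omega^{\infty-1}MT\theta$. The map is an equivalence whenever Proposition \ref{T} holds for the spaces admitting a $\theta$-structure. We do not decide whether it is an equivalence for general topological links.
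\end{remark}

\section{Applications}

\subsection*{1. Manifolds with corners}

Let $\theta$ be a structure that is empty except on $d$-dimensional $\CAT$ manifolds with corners. The basics are $U_S=\R^{d-|S|}\times[0,\infty)^S$ for finite sets $S$ with $|S|\leq d$. An embedding $U_S\to U_{S'}$ determines an injection $S\to S'$ by its effect on faces. This gives a functor to the category $\FI$ of finite sets and injections.

\begin{lemma}\label{FI}
The functor from these basics to $\FI$ is a right fibration, with fibre $B\CAT(d-|S|)$ over $S$ when $|S|\leq d$.
\end{lemma}
\begin{proof}
An embedding inducing a given injection restricts to an embedding of the deepest stratum $\R^{d-|S|}$ of $U_S$ into the corresponding stratum of $U_{S'}$. That stratum is also a Euclidean space of dimension $d-|S|$. We claim that this restriction is an equivalence of embedding spaces.

As in Lemma \ref{tau}, pass to germs at the centre. In the smooth case the claim follows by taking derivatives. In the other two cases, extend germs one face at a time, in order of increasing dimension. At each step the extensions form a torsor under the sheaf of germs of automorphisms of a half-space that fix its boundary. This sheaf is contractible: push the automorphism inwards and insert the identity on a collar. The claim follows.

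Finally $|\Emb(\R^m,\R^m)|\simeq\CAT(m)$ is grouplike, by Kister \cite{Ki} for $\Top$ and by Kuiper and Lashof \cite{KL} for $\mathrm{PL}$. So every morphism is cartesian, and the fibres are as stated.
\end{proof}

Hence $\cB_\theta\to\FI$ is a right fibration too. It corresponds to a functor $S\mapsto B(S)$ on $\FI^{\mathrm{op}}$, where $B(S)=\theta(U_S)_{h\CAT(d-|S|)}$. Put $B_\partial=\hocolim_{S\neq\emptyset}B(S)$. This maps to $B(\emptyset)$, and so to $B\CAT(d)$.

\begin{thm}\label{corners}
For smooth, PL or topological manifolds with arbitrary corners,
\[
B\Cob_\theta\simeq\Omega^{\infty-1}\cofib\big(B_\partial^{-\gamma_d}\longrightarrow B(\emptyset)^{-\gamma_d}\big).
\]
\end{thm}
\begin{proof}
Let $\cB_\partial\subset\cB_\theta$ be the full subcategory where $S\neq\emptyset$, and put $D^\circ(U)=D(\operatorname{int}U)$. On $\cB_\partial$ we have $D\simeq0$, since $U_S^+$ is contractible. Elsewhere $D=D^\circ$. So the fibre of $D^\circ\to D$ is the extension by zero of $D^\circ|_{\cB_\partial}$. No object of $\cB_\partial$ maps to an object outside it, so this extension is the left Kan extension. Therefore
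\[
MT\theta\simeq\cofib\Big(\hocolim_{\cB_\partial}D^\circ\longrightarrow\hocolim_{\cB_\theta}D^\circ\Big).
\]
The functor $D^\circ$ inverts all morphisms, and its value is the dual of the sphere $(\operatorname{int}U)^+$. The two terms are thus the Thom spectra of $-\gamma_d$ over the classifying spaces of $\cB_\partial$ and $\cB_\theta$. These classifying spaces are $B_\partial$ and $\hocolim_SB(S)\simeq B(\emptyset)$.
\end{proof}

\begin{proof}[Proof of Main Corollary \ref{maincor}]
A $\brac$-manifold is a manifold with corners with an injective labelling of the local faces at each point by $\{1,\dots,k\}$. Labellings together with compatible lifts form a structure. Its functor on $\FI^{\mathrm{op}}$ is $S\mapsto\coprod_{\iota}B(\iota S)$, summed over the injections $\iota\colon S\to\{1,\dots,k\}$. Hence $B_\partial\simeq\hocolim_{I\neq\emptyset}B(I)$ over the poset of nonempty subsets. On $B(I)$ the bundle $\gamma_d$ is $\gamma_{d-|I|}\oplus\R^I$. Now apply Theorem \ref{corners}.
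\end{proof}

\subsection*{2. Topological $4$-manifolds}

The cases $k=0$ and $k=1$ of the main corollary supply the dimension excluded in \cite{GLK}.

\begin{cor}
For every $B\to B\Top(4)$, the cobordism category of topological $4$-manifolds with $B$-structure has classifying space $\Omega^{\infty-1}B^{-\gamma_4}$. In particular $B\Cob_4^{\Top}\simeq\Omega^{\infty-1}MT\Top(4)$. If free boundary is allowed, the classifying space is
\[
\Omega^{\infty-1}\cofib\big(\Sigma^{-1}MT\Top(3)\to MT\Top(4)\big).
\]
\end{cor}

Taking $B$ to be a point shows that the framed topological and framed smooth cobordism categories both have classifying space $QS^{-3}$ in dimension four.

\subsection*{3. Admitting a new singularity}

Let $\cB'\subset\cB$ be a full subcategory that contains every basic embedding in one of its objects. For a singular manifold $W$, let $W'\subset W$ be the union of the open subsets belonging to $\cB'$. Let $\theta'$ agree with $\theta$ on families whose fibres satisfy $W=W'$, and be empty on all others. Let $\mathcal C\subset\cB_\theta$ be the full subcategory of basics not in $\cB'$.

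\begin{thm}\label{seq}
There is a fibre sequence
\[
B\Cob_{\theta'}\longrightarrow B\Cob_\theta\longrightarrow\Omega^{\infty-1}\hocolim_{U\in\mathcal C}D(U\setminus U').
\]
If $U\setminus U'\cong\R^m$ for all $U$ in $\mathcal C$, the base is $\Omega^{\infty-1}(B\mathcal C)^{-\gamma_m}$, where $\gamma_m$ is the tangent bundle of the new stratum.
\end{thm}
\begin{proof}
A basic in $\cB'$ has the same embeddings into $U$ as into $U'$. A basic outside $\cB'$ has no embeddings into $U'$, since it is isomorphic to arbitrarily small neighbourhoods of its centre. By Proposition \ref{kan}, the functor $U\mapsto D(U')$ is therefore the left Kan extension of $D|_{\cB'}$. So its colimit over $\cB_\theta$ is $MT\theta'$.

The cofibre of $D(U')\to D(U)$ is $D(U\setminus U')$. It vanishes outside $\mathcal C$, and no morphism leaves $\mathcal C$, so it is left Kan extended from $\mathcal C$. Taking colimits gives a cofibre sequence of spectra. Apply Main Theorem \ref{main}, whose proof is natural in $\theta$. In the last case $D(U\setminus U')$ inverts all morphisms and is dual to $(\R^m)^+$, so its colimit is the stated Thom spectrum.
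\end{proof}

For example, take $\CAT$ manifolds with unlabelled corners and no further structure. Raising the maximal depth from $j-1$ to $j\leq d$ gives the cofibre $MT\CAT(d-j)\wedge(B\Sigma_j)_+$, by Lemma \ref{FI}. The case $j=1$ is Genauer's sequence.

\section{Appendix}

We prove Propositions \ref{U} and \ref{T}. In (G2) we use two results of \cite{AFT}. The first is the existence of conically smooth partitions of unity. The second is the inverse function theorem: a conically smooth map of basics that preserves the cone locus, and whose derivative at a point of that locus is an isomorphism, is an isomorphism near that point.

This yields the following \emph{implicit function theorem}, which is classical in (G1). If $F\colon\R^q\times W\to\R^q$ is smooth and $\partial F/\partial s$ is invertible at $(s,x)$, then $(F,\mathrm{pr}_W)$ is an isomorphism near $(s,x)$. Indeed, in a basic chart centred at $x$ its derivative is triangular, with diagonal entries $\partial F/\partial s$ and the identity.

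\subsection*{A. The union lemma}

\begin{lemma}[Isotopy extension]\label{IE}
Let $N\subset W$ be open, $A\subset N$ compact, and $0\in T\subset\R^q$. Let $h\colon T\times N\to T\times W$ be an embedding over $T$ such that $h_0$ is the inclusion. After shrinking $T$ about $0$, there is an automorphism $H$ of $T\times W$ over $T$ with $H_0=\mathrm{id}$ and $H=h$ near $T\times A$.
\end{lemma}
\begin{proof}
In (G4) this is the stratum-preserving case of Siebenmann's isotopy extension theorem for locally conelike stratified sets \cite[\S6]{Si}.

In the other geometries choose a smooth, respectively PL, function $\chi\colon N\to[0,1]$ with compact support that equals $1$ near $A$. Put $\mu(s,y)=\chi(h_s^{-1}y)$ for $y\in h_s(N)$, and $\mu(s,y)=0$ otherwise. For $s$ in a small closed cube this function is smooth or PL with compact support. Hence it is Lipschitz in $s$, with a constant $\Lambda$ independent of $y$. Choose $\epsilon<1/\Lambda$ smaller than the radius of the cube.

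For $t\in[-\epsilon,\epsilon]^q$ and $r\in[0,1]$, put $\phi(t,r)=rt$ in the smooth cases. In the PL case let $\phi(t,r)$ be obtained by truncating each coordinate of $t$ to $[-\epsilon r,\epsilon r]$. In both cases $\phi$ is $\epsilon$-Lipschitz in $r$, with $\phi(t,1)=t$ and $\phi(t,0)=\phi(0,r)=0$. Define
\[
H_t(x)=h_{\phi(t,\chi(x))}(x)\quad\text{for }x\in N,\qquad H_t(x)=x\quad\text{otherwise}.
\]
Then $H$ is smooth or PL and preserves strata. Also $H_0=\mathrm{id}$, and $H_t=h_t$ near $A$.

Fix $t$ and $y$. The solutions $x$ of $H_t(x)=y$ correspond bijectively to the fixed points of $s\mapsto\phi(t,\mu(s,y))$. A solution $x$ gives $s=\phi(t,\chi(x))$, where $\chi$ is extended by zero. A fixed point $s$ gives $x=h_s^{-1}(y)$ if $y\in h_s(N)$; otherwise $s=0$, and it gives $x=y$. This self-map of $[-\epsilon,\epsilon]^q$ is a contraction, so $H$ is bijective.

Since $H_t$ is the identity outside a fixed compact set, $H$ is a homeomorphism. In the PL case we are done. In the smooth cases the fixed point depends smoothly on $(t,y)$ by the implicit function theorem, so $H^{-1}$ is smooth.
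\end{proof}

\begin{proof}[Proof of Proposition \ref{U}]
The following deduction is standard; compare \cite[\S6]{Si}. The set $K$ is a finite union of compact sets that have product charts. So it suffices to combine charts $e_0$ about $K_0$ and $e_1$ about $K_1$, leaving $e_0$ unchanged near $K_0$.

Apply Lemma \ref{IE} to $e_1^{-1}e_0$ near $K_0\cap K_1$, and replace $e_1$ by $e_1H$. The two charts now agree on $T'\times N'$, for some open $N'\supset K_0\cap K_1$. Restrict them to neighbourhoods of $K_0$ and $K_1$ whose intersection lies in $N'$, and glue. The result is a local isomorphism that is injective on the compact set $\{t\}\times(K_0\cup K_1)$. It is therefore an embedding near that set.
\end{proof}

\subsection*{B. Transversality}

\begin{proof}[Proof of Proposition \ref{T}]
In each geometry we find a function $g$ with $|g-f|<1$ whose zero set $M$ has a bicollar with coordinate $g$. We then put $W^\pm=\{\pm g>0\}$.

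\emph{(G1) and (G2).} Choose a smooth $g$ with $|g-f|<1/2$. By Sard's theorem we may add a small constant so that $0$ is a regular value on every stratum. The implicit function theorem shows that $g$ is a family over $\R$ near the compact set $M$. A product chart about $M$ is the required bicollar.

\emph{(G3).} Choose a PL function $g$ with $|g-f|<1/2$. Triangulate so that $g$ is simplicial and the filtration is by subcomplexes. Add a small constant so that $0$ is not the image of a vertex. Over the interior of an edge, a simplicial map to $\R$ is a PL product, compatibly with all subcomplexes.

\emph{(G4).} We use topological transversality in the following form, due to Kirby and Siebenmann \cite[Essay III, \S1]{KS} and, in the remaining dimensions, to Quinn \cite{Qu}, \cite[\S9.5]{FQ}. Call a proper function $g$ on a topological manifold $F$ with boundary \emph{regular} if $g^{-1}(0)$ is a submanifold with boundary $g^{-1}(0)\cap\partial F$ and has a bicollar with coordinate $g$. If $g$ is regular near $\partial F$, then an arbitrarily small change away from $\partial F$ makes it regular, with the bicollar unchanged near $\partial F$.

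A \emph{local face} of $W$ is a subset of a chart defined by the vanishing of some corner coordinates. It is a topological manifold with boundary. Suppose a subset $M$ meets every local face $F$ in a hypersurface with boundary $M\cap\partial F$. Then $M$ is a manifold with corners. To see this, build a germ of a chart face by face, starting from the deepest. At each step, a germ of a homeomorphism between the boundaries of two manifolds extends to a germ of a homeomorphism between the manifolds. The same argument gives standard charts for the intersection of $M$ with any union of faces on which the hypothesis holds.

We may ignore the components of $W$ that miss $f^{-1}[-1,1]$, so the depth is bounded. Let $W_j$ be the set of points of depth at least $j$. By descending induction on $j$ we construct $g$ on $W_j$, with $|g-f|<1$, and a depth-preserving bicollar of its zero set with coordinate $g$. We require $g$ to be regular on each local face in $W_j$.

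Let $F_j$ be the space of pairs consisting of a point of $W$ and a germ of a local face of codimension $j$ through it. This is a manifold with boundary. It maps properly onto $W_j$, with its interior mapping bijectively onto $W_j\setminus W_{j+1}$ and its boundary mapping to $W_{j+1}$.

The bicollar already constructed in $W_{j+1}$ moves points within their strata. It therefore preserves local faces and lifts to $\partial F_j$. The zero set of $g$ in $\partial F_j$ is a manifold, by the standard charts above, since the boundary of an orthant is a manifold. Extend $g$ and the bicollar as products over a thin collar of $\partial F_j$. Extend $g$ further over $F_j$ with $|g-f|<1$, and make it regular by the transversality theorem. The function and its bicollar descend to $W_j$, completing the induction. For $j=0$ the zero set is a compact manifold with corners with the required bicollar.
\end{proof}

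\end{document}
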